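\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\Sing}{\mathrm{SS}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{subsection}

\title{Zeros of overconvergent eigenforms and $p$-adic quantum unique ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

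\begin{document}

\begin{abstract}
We prove a $p$-adic analogue of quantum unique ergodicity for overconvergent
$U_p$-eigenforms of fixed weight and growing slope, answering a question of Calegari.
On the locus where the canonical subgroup exists, their zeros equidistribute to the
Gauss points of the supersingular circles on which the Hasse invariant has valuation
$1/(p+1)$. We also find their norms on every disc, up to a power of the slope. The
results hold for all primes and tame levels, in all integral weights and in almost all
of Serre's $p$-adic weights.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The purpose of this paper is to determine the shape of an overconvergent eigenform of
large slope: how big it is on each part of the modular curve, and where it vanishes.
The answer is a $p$-adic counterpart of quantum unique ergodicity, with a logarithmic
error term. We fix a prime $p$ once and for all; it may be $2$ or $3$.

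\subsection{Main results}\label{subsec: results}
We begin with the analogy that lies behind the problem. The quantum unique ergodicity
conjecture of Rudnick and Sarnak \cite{RS} predicts that Laplace eigenfunctions on a
compact hyperbolic surface spread out evenly as the eigenvalue grows. It was proved for
Hecke eigenfunctions on compact congruence surfaces by Lindenstrauss \cite{Lin}. For
holomorphic eigenforms of large weight the corresponding statement is due to
Holowinsky and Soundararajan \cite{HS}, and it implies that the zeros equidistribute
\cite{Rud}.

On the $p$-adic side, $U_p$ is a compact operator on overconvergent modular forms of a
fixed weight, and the slope of an eigenform plays the role of the Laplace eigenvalue.
This dictionary was suggested by Blasius and developed by Calegari \cite[\S 5]{Cal};
see also \cite{Von}. Calegari asked for the analogue of quantum unique ergodicity,
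that is, for a description of the norms and the zeros of the eigenforms as the slope
tends to infinity. The eigenforms in question are not classical once the slope is
large.

To give the answer we introduce some notation. Let $N\geq 5$ be prime to $p$, and
divisible by $3$ if $p=2$. This loses nothing, since a form of smaller level can be
pulled back. Let $X$ be the Berkovich curve over $\Cp$ attached to $X_1(N)$, and let
$h\colon X\to[0,1]$ be the truncated valuation of the Hasse invariant. Set
\[
a=\frac1{p+1},\qquad b=\frac p{p+1},\qquad X(r)=\{h\leq r\},\qquad X^\circ=\{h<b\}.
\]
Every overconvergent eigenform of finite slope, in the weights that we consider,
extends to $X^\circ$. Let $\Sing$ be the set of supersingular points of the special
fibre. For $x\in\Sing$ and $0<r<1$, the locus $h=r$ in the residue disc of $x$ is a
circle, and we write $\xi_{x,r}$ for its Gauss point. Finally, put
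\[
g(r)=\max\Bigl(0,\frac{r-a}{b-a}\Bigr).
\]

Fix a weight $\kappa$. It may be any integer or, more generally, any Diophantine
$p$-adic weight in the sense of Definition \ref{def: diophantine}. Let $\phi$ be an
overconvergent form of weight $\kappa$ and level $\Gamma_1(N)$ with
$U_p\phi=\alpha\phi$, whose slope $\sigma=v(\alpha)$ is finite and sufficiently large.
We scale $\phi$ so that $\|\phi\|_{X(0)}=1$. Logarithms are to the base $p$. Our first
theorem gives the size of $\phi$.

\begin{theorem}\label{thm: size}
Uniformly for $0\leq r<b$, we have
\[
\log\|\phi\|_{X(r)}=\sigma g(r)+O(\log\sigma).
\]
Moreover, for every point $\xi\in X^\circ$ of type $2$, we have
\[
\log|\phi(\xi)|=\sigma g(h(\xi))+O_\xi(\log\sigma).
\]
\end{theorem}

The points of type $2$ include the supremum norms on closed discs of any radius in
$|\Cp^\times|$. Thus, up to a power of $\sigma$, the size of $\phi$ on a fixed disc
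depends only on the valuation of the Hasse invariant there. The second theorem locates
the zeros, which are always counted with multiplicity.

\begin{theorem}\label{thm: zeros}
Let $a<r<b$, and fix disjoint open neighbourhoods of the points $\xi_{x,a}$,
$x\in\Sing$, in $X(r)$. Each of them contains
\[
\frac{p+1}{p-1}\,\sigma+O(\log\sigma)
\]
zeros of $\phi$, and the rest of $X(r)$ contains $O(\log\sigma)$ zeros. In particular,
as $\sigma\to\infty$,
\[
\frac1\sigma\dv(\phi)\longrightarrow\frac{p+1}{p-1}\sum_{x\in\Sing}\delta_{\xi_{x,a}}
\]
weakly as measures on $X^\circ$.
\end{theorem}

Here the implied constants depend on $r$ and on the neighbourhoods. There is no
exceptional set of eigenforms, and $\phi$ is not required to be an eigenvector for any
Hecke operator other than $U_p$. The error term cannot be improved in general (Remark
\ref{rem: sharp}). We also show that every zero of $\phi$ in $X(r)$ has multiplicity
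$O_r(\log\sigma)$ (Corollary \ref{cor: multiplicity}).

\subsection{The proof of the main results}
We sketch the argument for $\kappa=0$, pretending that there is only one supersingular
point. Write $\lambda(r)$ for the logarithm of the norm of $\phi$ on the circle $h=r$.
This is a convex function with $\lambda(0)=0$. The equation $U_p\phi=\alpha\phi$ gives
$\lambda(r)\leq\lambda(a)+\sigma+O(1)$ for $r<b$, and hence
$2\lambda(1/2)\leq2\lambda(a)+\sigma+O(1)$. The difficulty is to find an inequality in
the opposite direction, because the sum which defines $U_p\phi$ has a great deal of
cancellation.

On the disc $h\geq1/2$, which is not contained in the domain of $\phi$, the $p+1$
multivalued functions $E\mapsto\phi(E/D)$ are all defined, where $D$ runs over the
subgroups of order $p$. Their Wronskian $W$ is single-valued up to sign, so it obeys
the maximum principle. On the circle $h=1/2$, a sum of $p$ of these functions equals
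$p\alpha\phi$, so the cancellation makes $W$ small. On the smaller disc $h\geq b$ all
$p+1$ functions have the same size, and we show that their Wronskian is as large as it
can be, up to a power of $\sigma$. Comparing the two estimates gives
\[
(p+1)\lambda(a)\leq 2\lambda\bigl(\tfrac12\bigr)
+(p-1)\lambda\bigl(\tfrac1{2p}\bigr)-\sigma+O(\log\sigma).
\]
Together with convexity, this forces $\lambda=\sigma g+O(\log\sigma)$. It also shows
that the maximum principle is almost an equality for $W$. So $W$ has few zeros, and
this stops the zeros of $\phi$ from collecting in a small disc.

\subsection{The assumption on the weight}
We work with Serre's weights \cite{Ser}, which are the elements of
$\XX=\varprojlim_n\Z/(p-1)p^n\Z$. Write $\kappa_p$ for the image of $\kappa\in\XX$ in
$\Zp$.

\begin{definition}\label{def: diophantine}
A weight $\kappa\in\XX$ is \emph{Diophantine} if for every integer $c\geq1$ there is a
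constant $C$ such that $|c\kappa_p-n|_p\geq(2+|n|_\infty)^{-C}$ for all integers
$n\neq c\kappa_p$.
\end{definition}

By Liouville's inequality, $\kappa$ is Diophantine whenever $\kappa_p$ is algebraic
over $\Q$. This covers the integral weights and their twists by tame characters. By the
Borel--Cantelli lemma, almost every element of $\XX$ is Diophantine. The condition is
used once, in the proof of Proposition \ref{prop: lower}. We do not treat the remaining
elements of $\XX$, nor the points of weight space outside $\XX$.

\subsection{Beyond the canonical locus}
Let $X_0(p)$ be the curve over $X$ which classifies pairs $(E,C)$ with $C$ of order
$p$, and let $\deg\colon X_0(p)\to[0,1]$ be the degree of $C$ (see
\S\ref{subsec: canonical}). The canonical subgroup identifies $X^\circ$ with
$\{\deg>a\}$, and there $\deg=1-h$. When the weight is an integer, Buzzard \cite{Buz}
showed that $\phi$ extends to the larger region $\{\deg>0\}$, and we can describe it on
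the whole of this region. Let $\zeta_{x,d}$ be the Gauss point of the circle $\deg=d$
above $x\in\Sing$. Define $\widetilde g$ on $(0,1]$ by $\widetilde g(d)=g(1-d)$ for
$d\geq a$ and $\widetilde g(d)=1+\widetilde g(pd)$ for $d\leq a$.

\begin{theorem}\label{thm: integral}
Assume that $\kappa\in\Z$. For every point $\xi$ of type $2$ in $\{\deg>0\}$ we have
$\log|\phi(\xi)|=\sigma\widetilde g(\deg\xi)+O_\xi(\log\sigma)$. As $\sigma\to\infty$,
\[
\frac1\sigma\dv(\phi)\longrightarrow\sum_{x\in\Sing}
\Bigl(\frac{p+1}{p-1}\,\delta_{\zeta_{x,b}}
+\sum_{j\geq0}p^j(p+1)\,\delta_{\zeta_{x,a/p^j}}\Bigr)
\]
weakly as measures on $\{\deg>0\}$.
\end{theorem}

\subsection{Relation to other work}
Gouv\^ea and Mazur \cite{GM} began the study of the non-classical eigenfunctions of
$U_p$ in a fixed weight. The closest earlier theorem known to us is Loeffler's
\cite{Loe}, for $p=2$, tame level $1$ and weight $0$. Using the explicit matrix
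factorization of Buzzard and Calegari \cite{BC}, he shows that for $5/12<r<7/12$ the
$n$th cuspidal eigenform, suitably scaled, is congruent to the $n$th power of a
coordinate on the disc $X(r)$. This counts the zeros in that disc, but does not say how
they are distributed inside $X(5/12)$. Much more is known about the eigenvalues,
through the work on the ghost conjecture in \cite{LTXZ,Wang}. The recent preprint
\cite{Div} contains results on spectral expansions and on the density of the span of
the finite slope forms. Our proofs use none of these results, and need no hypothesis on
residual Galois representations.

The upper bound for $\phi$ in terms of its norm on $X(a)$ is the usual estimate from
the theory of analytic continuation \cite{Buz,Kas}. Exploiting a linear relation
through its Wronskian is the method of Cartan's second main theorem and of the $abc$
theorems for function fields; see \cite{BM}. The principle that $p$-adic Wronskians
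lose only a polynomial factor, and its proof by induction on the number of functions,
go back to Dwork and Robba \cite{DR}.

\subsection{Outline of the paper}
Section \ref{sec: prelim} collects what we need about canonical subgroups, eigenforms
and analytic curves. In Section \ref{sec: wronskian} we construct the Wronskian and
bound it from above and below. Section \ref{sec: equidistribution} compares the two
bounds and deduces the three theorems.

\subsection*{Notation and conventions}
We normalize $v(p)=1$ and $|p|=p^{-1}$. Analytic spaces are Berkovich spaces over
$\Cp$, and $\|\cdot\|_V$ is the supremum norm on $V$. The Hodge bundle $\omega$ carries
the metric given by its integral model. Weak convergence is tested against continuous
functions of compact support. The constants implied by $O$, $\ll$ and $\asymp$ may
depend on $p$, $N$, $\kappa$ and the auxiliary choices made below, and on anything
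indicated in a subscript. They never depend on $\phi$.

\section{Overconvergent eigenforms and analytic curves}\label{sec: prelim}

In this section we recall the geometry of the supersingular discs and write down the
eigenvalue equation on $X^\circ$. We end with two general estimates for functions on a
curve.

\subsection{Canonical subgroups}\label{subsec: canonical}
We use level structures $\mu_N\hookrightarrow E$, push them forward along isogenies,
and omit them from the notation. Fix a lift $A$ of the Hasse invariant to a modular
form of weight $p-1$ and level $\Gamma_1(N)$ over $\Zp$. Such a lift exists for
$p\geq3$ because the weight is at least $2$. For $p=2$ we take the theta series of
$m^2+mn+n^2$. Then $h=\min(1,v(A))$.

For $x\in\Sing$, let $B_x\subset X$ be its residue disc, and choose a generator
$\eta_x$ of $\omega$ over the completed local ring of the integral model at $x$. The
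Hasse invariant has simple zeros, so $t=t_x=A/\eta_x^{p-1}$ identifies $B_x$ with the
open unit disc. The point $\xi_{x,r}$ is the Gauss norm of radius $p^{-r}$ in this
coordinate. As $r\to0$ it tends to the unique Shilov point $\xi_0$ of $X(0)$. We call
the union of $\xi_0$ and the $\xi_{x,r}$ with $0<r<b$ the \emph{skeleton}. Its
complement in $X^\circ$ is a disjoint union of open discs. On each of these $h$ is
constant and $\omega$ has a generator of norm $1$.

If $D\subset E$ has order $p$, let $\pi_D\colon E\to E/D$ be the quotient map. Then
$\pi_D^*\colon\omega_{E/D}\to\omega_E$ multiplies norms by $p^{-\deg D}$, which defines
$\deg D\in[0,1]$. We have $\deg(E[p]/D)=1-\deg D$. If $E\in B_x$, then
$E/D\in B_{x'}$, where $x\mapsto x'$ is the permutation of $\Sing$ given by the
Frobenius isogeny.

\begin{proposition}[Katz--Lubin]\label{prop: katz}
Let $E\in X$ and put $h=h(E)$.
\begin{enumerate}
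\item If $h<b$, then $E$ has a canonical subgroup $H$, which varies analytically with
$E$, and $\deg H=1-h$. For every other $D$ we have $\deg D=h(E/D)=h/p$, and $E[p]/D$ is
the canonical subgroup of $E/D$.
\item If $h\geq b$, then every $D$ satisfies $\deg D=h(E/D)=a$, and $E[p]/D$ is the
canonical subgroup of $E/D$.
\item We have $h(E/H)=ph$ if $h<a$, $h(E/H)\geq b$ if $h=a$, and $h(E/H)=1-h$ if
$a<h<b$.
\end{enumerate}
\end{proposition}

\begin{proof}
See \cite[Thm.~3.10.7]{Katz} and \cite[Thm.~3.3]{Buz}. The degree of $D$ is the sum of
the valuations of its non-zero points in the formal group, so it can be read off from
the Newton polygon of $[p]$ computed there.
\end{proof}

In particular, $(E,D)\mapsto E/D$ is an isomorphism from the \emph{anticanonical
locus} $\{h(E)<b,\ D\neq H\}$ in $X_0(p)$ onto $\{h<a\}$.

\begin{lemma}\label{lem: skeleton}
Let $a<r\leq b$ and let $(E,D)$ be a point of $X_0(p)$ above $\xi_{x,r}$. Then $E/D$
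lies on the skeleton. If $r<b$, there is exactly one anticanonical point above
$\xi_{x,r}$.
\end{lemma}

\begin{proof}
The map $X_0(p)\to X$ is open, so every neighbourhood of $(E,D)$ contains points at
which $h(E)$ is slightly less than $r$. By Proposition \ref{prop: katz}, the function
$h(E/D)$ is therefore not locally constant at our point. Since $h$ is locally constant
off the skeleton, the first claim follows. An anticanonical point above $\xi_{x,r}$
must then map to $\xi_{x',r/p}$, which gives the second.
\end{proof}

For a section $F$ of $\omega^k$ we write $F_D=\pi_D^*(F(E/D))\in\omega_E^k$. Thus
$|F_D|\asymp|F(E/D)|$. For $h=h(E)<b$, Proposition \ref{prop: katz} gives
\begin{equation}\label{eq: valuations}
v(A_D)=h\quad\text{if }D\neq H,\qquad\qquad v(A_H)=p(1-h)\quad\text{if }a<h<b.
\end{equation}

\begin{lemma}\label{lem: unit}
On the anticanonical locus we have $|A_D/A-1|<1$.
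\end{lemma}

\begin{proof}
View $u=A_D/A$ as a function on $\{h<a\}$. By \eqref{eq: valuations} we have
$|u-1|\leq1$. The $q$-expansion of $A$ is congruent to $1$, so $\|u-1\|_{X(0)}<1$. The
convex function $r\mapsto\log|(u-1)(\xi_{x,r})|$ is thus at most $0$ on $(0,a)$ and has
a negative limit at $0$. Hence it is negative throughout.
\end{proof}

\subsection{Eigenforms of finite slope}\label{subsec: eigenforms}
Write $\kappa=k+(p-1)s$ with $k\in\Z$ and $s\in\Zp$, taking $s=0$ if $\kappa\in\Z$.
Following Coleman \cite{Col}, an overconvergent form of weight $\kappa$ is a $q$-series
$\phi=FA^s$, where $F\in H^0(X(r),\omega^k)$ for some $r>0$. Powers with exponent $s$
of functions congruent to $1$ are defined by the binomial series. By the norms and
zeros of $\phi$ we mean those of $F$. A different choice of $k$, $s$ or $A$ multiplies
$F$ by a fixed nowhere vanishing section on $X^\circ$ whose norm is bounded above and
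below, so the choices do not affect our theorems.

From now on $U_p\phi=\alpha\phi$, $\sigma=v(\alpha)$ is finite and large, and
$\|F\|_{X(0)}=1$. On $q$-expansions, the eigenvalue equation reads
\begin{equation}\label{eq: eigen}
p\alpha F=\sum_{D\neq H}F_D\,(A_D/A)^s.
\end{equation}
If $F$ is defined on $X(r)$, then by Proposition \ref{prop: katz} and Lemma
\ref{lem: unit} the right-hand side is defined on $\{h\leq pr\}\cap X^\circ$.
Iterating, we see that $F$ extends to $X^\circ$ and that \eqref{eq: eigen} holds there.
We put
\[
\lambda_x(r)=\log|F(\xi_{x,r})|,\qquad\lambda_x(0)=0,\qquad
\Lambda=\log\|F\|_{X(a)}.
\]

\begin{lemma}\label{lem: convex}
\begin{enumerate}
\item The function $\lambda_x$ is continuous, convex and piecewise affine on $[0,b)$.
Its derivative jumps at $r>0$ by the number of zeros of $F$ on the circle $h=r$ in
$B_x$. Also $\log\|F\|_{X(r)}=\max(0,\max_x\lambda_x(r))$.
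\item The number of zeros of $F$ in $X(r)$ is
$k\deg\omega+\sum_x\lambda_x'(r^+)$.
\item Uniformly for $0\leq r<b$, we have
$\lambda_x(r)\leq\Lambda+\sigma g(r)+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the theory of Newton polygons, together with the maximum principle on the
discs off the skeleton. The reduction of $F$ is a non-zero rational section of
$\omega^k$ on the special fibre, of order $-\lambda_x'(0^+)$ at $x$. Taking its degree
gives (2) for $r=0$, and the general case follows from (1). Finally,
\eqref{eq: eigen} gives $\log\|F\|_{X^\circ}\leq\Lambda+\sigma+O(1)$. Since
$\lambda_x\leq\Lambda$ on $[0,a]$, part (3) follows by convexity.
\end{proof}

\subsection{Branches and residues}
Let $Y$ be a smooth affinoid curve and let $y$ be a point of type $2$ which is not in
its boundary. We use the following standard facts, for which see \cite{BPR}. The point
$y$ has an open neighbourhood which, after removing $y$, is a disjoint union of
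infinitely many open discs and finitely many open annuli. These components correspond
to the \emph{branches} at $y$. Each branch $\beta$ is represented by arbitrarily thin
annuli, with a coordinate $z$ such that $|z|$ increases to $1$ as we approach $y$. If
$G$ is meromorphic and non-zero near $y$, then on a thin enough annulus $|G|$ is a
constant multiple of $|z|^n$. We write $n=\ord_\beta G$. We have
\[
\ord_\beta G=\Res_\beta(dG/G),\qquad\sum_\beta\ord_\beta G=0,
\]
and almost all terms in the sum vanish. If $G$ is analytic and $\beta$ is a disc, then
$\ord_\beta G$ is the number of zeros of $G$ in that disc. A morphism to another smooth
curve which is non-constant near $y$ maps the branches at $y$ onto the branches at the
image of $y$.

\begin{lemma}\label{lem: branches}
\begin{enumerate}
\item There is a constant $C=C(Y,y)$ such that
\[
|\ord_\beta G|_\infty\leq C\log\bigl(\|G\|_Y/|G(y)|\bigr)
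\]
for all branches $\beta$ and all $G\in\OO(Y)$ with $G(y)\neq0$.
\item If $G$ is meromorphic and $t$ is analytic near $y$, then
$|\Res_\beta(G\,dt)|\leq|G(y)|\,|t(y)|$ for every $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\beta$ is a disc, then $\ord_\beta G\geq0$. If $\beta$ is one of the finitely many
annuli, of logarithmic length $l$, then $\log|G|$ is convex along it, with initial
slope $-\ord_\beta G$. Hence $-l\ord_\beta G\leq\log(\|G\|_Y/|G(y)|)$. This bounds the
sum of the negative orders, and (1) follows because the orders add up to zero.

For (2), the residue is the constant term of the Laurent series $G\cdot z\,dt/dz$. For
every Gauss norm on the annulus it is therefore bounded by $|G|\,|t|$. Now let
$|z|\to1$.
\end{proof}

\section{Wronskians on supersingular discs}\label{sec: wronskian}

In this section we fix $x\in\Sing$. We attach a Wronskian to $\phi$ on a closed disc in
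$B_x$, and estimate it first on the boundary of the disc and then at $\xi_{x,b}$.

\subsection{Construction}
Write $t=t_x$, and consider the closed discs and the circle
\[
Z=\{v(t)\geq\tfrac12\},\qquad Z_0=\{v(t)\geq b\},\qquad Z_1=\{v(t)=\tfrac12\}
\]
in $B_x$. Note that $a<\tfrac12<b$. Let $Y\to Z$ be the finite \'etale cover which
classifies orderings $(D_0,\dots,D_p)$ of the subgroups of order $p$ of $E$, and let
$\tau_i\colon Y\to B_{x'}$ be the map given by $E/D_i$. By Proposition
\ref{prop: katz}, the image of $\tau_i$ lies in $\{\frac1{2p}\leq h\leq\frac12\}$. We
therefore have functions
\[
F_i=F_{D_i}/\eta_x^k\in\OO(Y),\qquad A_i=A_{D_i}/\eta_x^{p-1}\in\OO(Y)^\times.
\]
If $s$ is rational, with denominator $e$ (which is prime to $p$), we enlarge $Y$ by
adjoining an $e$th root of each $A_i$. In all cases $Y\to Z$ is a torsor under a finite
group $\Gamma$, and it does not depend on $\phi$. It need not be connected. Let $Y_0$
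and $Y_1$ be the preimages of $Z_0$ and $Z_1$.

The derivation $\partial=d/dt$ extends uniquely to $Y$. It is bounded for the supremum
norm on each of the reduced affinoids $Y$, $Y_0$ and $Y_1$.

\begin{definition}
Put $\nabla_i=\partial+s\,\partial A_i/A_i$. The \emph{Wronskian of $\phi$ at $x$} is
\[
W=\det\bigl(\nabla_i^{\,m}F_i\bigr)_{0\leq m,i\leq p}\in\OO(Y).
\]
\end{definition}

The group $\Gamma$ permutes the columns of this matrix, so $W^2\in\OO(Z)$. Fix a point
$y\in Y$ above $\xi_{x,b}$. It has type $2$ and is not in the boundary of $Y$. By the
maximum principle on $Z$,
\begin{equation}\label{eq: maximum}
|W(y)|=\|W\|_{Y_0}\leq\|W\|_Y=\|W\|_{Y_1}.
\end{equation}

\subsection{The upper bound}
This is where the size of the eigenvalue enters.

\begin{proposition}\label{prop: upper}
We have
\[
\log\|W\|_Y\leq\lambda_x\bigl(\tfrac12\bigr)+\lambda_{x'}\bigl(\tfrac12\bigr)
+(p-1)\lambda_{x'}\bigl(\tfrac1{2p}\bigr)-\sigma+O(1).
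\]
\end{proposition}

\begin{proof}
By \eqref{eq: maximum} it is enough to bound $W$ on a connected component of $Y_1$. On
such a component, one fixed $D_i$ is the canonical subgroup. For $j\neq i$ the function
$u_j=(A_j/t)^s$ is analytic by Lemma \ref{lem: unit}, and $|u_j|=1$. Put
$\nabla=\partial+s/t$, so that $u_j\nabla_jG=\nabla(u_jG)$ for all $G$. Writing
$f=F/\eta_x^k$, we deduce from \eqref{eq: eigen} that
\[
\sum_{j\neq i}u_j\nabla_j^{\,m}F_j=p\alpha\,\nabla^mf\qquad\text{for all }m\geq0.
\]
Without changing $|W|$, we may thus replace one of the columns with $j\neq i$ by the
column $(p\alpha\nabla^mf)_m$. The entries of the new column are
$\ll p^{\lambda_x(1/2)-\sigma}$. By Proposition \ref{prop: katz}, the entries of column
$i$ are $\ll p^{\lambda_{x'}(1/2)}$, and those of the other $p-1$ columns are
$\ll p^{\lambda_{x'}(1/(2p))}$.
\end{proof}

\subsection{The lower bound}
We first describe the branches at $y$ that we will use.

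\begin{lemma}\label{lem: good branch}
We have $\tau_i(y)=\xi_{x',a}$ for every $i$. For every $i$ there is a branch $\beta_i$
at $y$, along which $a<h(E)<b$ and $D_i$ is canonical. It satisfies
$\ord_{\beta_i}(A_j/A_i)\neq0$ for all $j\neq i$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem: skeleton} and Proposition
\ref{prop: katz}(2). Choose $\beta_i$ mapping under $\tau_i$ to the branch at
$\xi_{x',a}$ on which $h>a$. By Proposition \ref{prop: katz}, the inequality
$h(E/D_i)>a$ forces $h(E)<b$ and $D_i=H$. By \eqref{eq: valuations} we have
$v(A_j/A_i)=(p+1)h(E)-p$ along $\beta_i$, and this is not constant.
\end{proof}

For the rest of this section we work under the following hypothesis. We will see in
\S\ref{subsec: radial} that it holds for every $x$.

\begin{assumption}\label{ass}
We have $\lambda_{x'}(a)\geq\Lambda-a\sigma/4$.
\end{assumption}

Choose $\rho\in\Cp$ with $\log|\rho|=\lambda_{x'}(a)$. By Proposition
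\ref{prop: katz}(2), Lemma \ref{lem: good branch}, Lemma \ref{lem: convex}(3) and the
assumption,
\begin{equation}\label{eq: sizes}
\|F_i/\rho\|_{Y_0}\ll1,\qquad|F_i(y)/\rho|\asymp1,\qquad
\log\|F_i/\rho\|_Y=O(\sigma).
\end{equation}
We now express $W$ as an ordinary Wronskian. If $s$ is rational, let
$T_i=(A_i^{1/e})^{es}\in\OO(Y)^\times$. If $s$ is irrational, let the $T_i$ be
invertible variables, and extend $\partial$ to $\OO(Y)[T_0^{\pm1},\dots,T_p^{\pm1}]$ by
$\partial T_i=s(\partial A_i/A_i)T_i$. In the latter case, the norms and orders of a
function times a monomial in the $T_i$ will mean those of the function. In both cases
we set
\[
\psi_i=\rho^{-1}F_iT_i,\qquad\text{so that}\qquad
\Wr(\psi_0,\dots,\psi_p)=\rho^{-(p+1)}\,T_0\cdots T_p\,W,
\]
where $\Wr$ denotes the Wronskian with respect to $\partial$. When $s$ is rational, we
have to exclude approximate linear relations between the $\psi_i$.

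\begin{lemma}\label{lem: independence}
Suppose that $s$ is rational and that Assumption \ref{ass} holds. Then
\[
\Bigl|\sum_jc_j\psi_j(y)\Bigr|\gg\max_j|c_j|
\]
uniformly in $c_0,\dots,c_p\in\Cp$.
\end{lemma}

\begin{proof}
We may assume that $c_i=1$ for some $i$ and that $|c_j|\leq1$ for all $j$. Put
$\psi=\sum_jc_j\psi_j$. We work on a thin annulus representing $\beta_i$. For $r<b$
close to $b$, let $y_r$ be its point above $\xi_{x,r}$, so that $y_r\to y$ as $r\to b$.
Let $u_j$ and $f$ be as in the proof of Proposition \ref{prop: upper}. For $j\neq i$
the function $T_j/u_j$ is an $e$th root of $t^{es}$. Hence $T_j=\epsilon_jTu_j$, where
$T$ is one such root and the $\epsilon_j$ are $e$th roots of unity.

The stabilizer of $y_r$ in $\Gamma$ acts by isometries on the residue field of $y_r$.
Its orbits on $\{0,\dots,p\}$ correspond to the points of $X_0(p)$ above $\xi_{x,r}$.
So it fixes $i$, and by Lemma \ref{lem: skeleton} it is transitive on the other $p$
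indices. It therefore contains an element $\gamma$ of $p$-power order which permutes
these $p$ indices cyclically. This element fixes $F_i$, $T_i^e$ and $T^e$. Since $e$ is
prime to $p$, it also fixes $T_i$ and $T$. Using \eqref{eq: eigen}, we get
\[
\sum_{m=0}^{p-1}\gamma^m\psi
=p\psi_i+c\rho^{-1}T\sum_{j\neq i}F_ju_j
=p\bigl(\psi_i+c\alpha\rho^{-1}Tf\bigr)
\]
at $y_r$, where $c=\sum_{j\neq i}c_j\epsilon_j$. Note that $|c|\leq1$ and that $c$ does
not depend on $r$.

Suppose that the two terms in the last bracket have different absolute values for a
sequence of $r$ tending to $b$. For these $r$ we have
$|\psi(y_r)|\geq|p|\,|\psi_i(y_r)|$. Passing to the limit and using \eqref{eq: sizes}
proves the lemma.

Otherwise the two terms have the same absolute value for all $r$ close to $b$, and we
derive a contradiction. By Lemma \ref{lem: skeleton} we have
$\tau_i(y_r)=\xi_{x',1-r}$, so the equality says that
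\begin{equation}\label{eq: tie}
\lambda_x(r)-\lambda_{x'}(1-r)=\sigma-\log|c|+L(r),
\end{equation}
where $L(r)=sr-(k+ps)(1-r)$ does not depend on $\phi$. Letting $r\to b$ and using
Assumption \ref{ass}, we find
\[
\lim_{r\to b}\lambda_x(r)\geq\sigma+\lambda_{x'}(a)-O(1)
\geq\Lambda+\tfrac34\sigma-O(1).
\]
As $\lambda_x(a)\leq\Lambda$ and $b-a<1$, convexity gives
$\lambda_x'(r)\geq\frac34\sigma-O(1)$ for $r$ close to $b$. Convexity and
$\Lambda\geq0$ also give $\lambda_{x'}'(1-r)\geq\lambda_{x'}(a)/a\geq-\frac14\sigma$.
So the left-hand side of \eqref{eq: tie} has derivative at least $\frac12\sigma-O(1)$
near $b$, while the right-hand side has bounded derivative. This is impossible for
large $\sigma$.
\end{proof}

\begin{proposition}\label{prop: lower}
Under Assumption \ref{ass}, we have
$\log|W(y)|\geq(p+1)\lambda_{x'}(a)-O(\log\sigma)$.
\end{proposition}

\begin{proof}
If $s$ is irrational, call a tuple \emph{admissible} if it consists of distinct
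$\psi_i$. If $s$ is rational, call a tuple of linear combinations of the $\psi_i$
admissible if their coefficient vectors form part of a basis of $\OO_{\Cp}^{p+1}$. By
\eqref{eq: sizes} and the boundedness of $\partial$ on $Y_0$ and $Y$, the Wronskian $P$
of any admissible tuple satisfies
\begin{equation}\label{eq: trivial}
|P(y)|\ll1,\qquad\log\|P\|_Y\leq O(\sigma).
\end{equation}
We prove by induction on the length of the tuple that, uniformly in the tuple,
\begin{equation}\label{eq: claim}
|P(y)|\geq\sigma^{-O(1)}.
\end{equation}
The proposition is the case of $(\psi_0,\dots,\psi_p)$. Note that \eqref{eq: trivial},
\eqref{eq: claim} and Lemma \ref{lem: branches}(1) imply that $\ord_\beta P=O(\sigma)$
for every branch $\beta$ at $y$.

The empty tuple has Wronskian $1$. For length one, \eqref{eq: claim} follows from
\eqref{eq: sizes} and Lemma \ref{lem: independence}. Now let $(\mathbf f,f_1,f_2)$ be
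admissible, where $\mathbf f$ is a possibly empty tuple, and put $P=\Wr(\mathbf f,f_1)$
and $Q=\Wr(\mathbf f,f_2)$. Jacobi's identity for Wronskians says that
\[
\Wr(\mathbf f)\Wr(\mathbf f,f_1,f_2)=P\,\partial Q-Q\,\partial P.
\]
Since $|\Wr(\mathbf f)(y)|\ll1$, it suffices to bound the right-hand side from below at
$y$.

Suppose first that $s$ is irrational, with $f_1=\psi_i$ and $f_2=\psi_j$. The function
$\partial Q/Q-\partial P/P$ is meromorphic near $y$, and
\[
\Res_{\beta_i}\Bigl(\frac{\partial Q}Q-\frac{\partial P}P\Bigr)dt=n+cs,\qquad
n=\ord_{\beta_i}Q-\ord_{\beta_i}P,\quad c=\ord_{\beta_i}(A_j/A_i).
\]
By induction $n=O(\sigma)$. By Lemma \ref{lem: good branch}, $c$ is one of finitely
many non-zero integers which do not depend on $\phi$. Since $\kappa_p=k+(p-1)s$ is
irrational and $\kappa$ is Diophantine, we have $|n+cs|_p\geq\sigma^{-O(1)}$. As
$|t(y)|\leq1$, Lemma \ref{lem: branches}(2) gives
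\[
|(P\,\partial Q-Q\,\partial P)(y)|\geq|P(y)|\,|Q(y)|\,|n+cs|_p\geq\sigma^{-O(1)}.
\]

Now suppose that $s$ is rational. Choose a branch $\beta$ at $y$ which is a disc
containing no zero of $P$. Choose $c\in\Cp$ such that $Q_1=Q-cP$ vanishes at some point
of this disc. If $|c|\leq1$, then $Q_1$ is the Wronskian of the admissible tuple
$(\mathbf f,f_2-cf_1)$. If $|c|>1$, it is $-c$ times the Wronskian of the admissible
tuple $(\mathbf f,f_1-c^{-1}f_2)$. In both cases the induction hypothesis gives
$|Q_1(y)|\geq\sigma^{-O(1)}$, and the positive integer $n=\ord_\beta Q_1$ is
$O(\sigma)$. The differential $dQ_1/Q_1-dP/P$ has residue $n$ along $\beta$, and
$|n|_p\geq1/n$. So Lemma \ref{lem: branches}(2) gives
\[
|(P\,\partial Q-Q\,\partial P)(y)|=|(P\,\partial Q_1-Q_1\,\partial P)(y)|
\geq|P(y)|\,|Q_1(y)|/n\geq\sigma^{-O(1)}.
\]
The induction has at most $p$ steps, so the exponents remain bounded.
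\end{proof}

\section{Equidistribution}\label{sec: equidistribution}

We now combine the two bounds. We treat the skeleton first, then the discs attached to
it, and finally the zeros.

\subsection{Norms along the skeleton}\label{subsec: radial}

\begin{proposition}\label{prop: radial}
For every $x\in\Sing$ we have $\lambda_x(r)=\sigma g(r)+O(\log\sigma)$, uniformly for
$0\leq r<b$. Moreover, the Wronskian $W$ of $\phi$ at $x$ satisfies
\begin{equation}\label{eq: flat}
\log\|W^2\|_Z=O(\log\sigma),\qquad\log\|W^2\|_{Z_0}=O(\log\sigma).
\end{equation}
\end{proposition}

\begin{proof}
We first show that $\Lambda=O(\log\sigma)$. We may assume that $\Lambda>0$. Then
$\Lambda=\lambda_{x'}(a)$ for some $x$, and Assumption \ref{ass} holds for this $x$.
Since $g(\frac12)=\frac12$, Lemma \ref{lem: convex}(3) gives
$\lambda_x(\frac12)+\lambda_{x'}(\frac12)\leq2\Lambda+\sigma+O(1)$. Convexity gives
$\lambda_{x'}(\frac1{2p})\leq\frac{p+1}{2p}\Lambda\leq\frac34\Lambda$. Hence, by
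\eqref{eq: maximum} and Propositions \ref{prop: upper} and \ref{prop: lower},
\[
(p+1)\Lambda\leq2\Lambda+\tfrac34(p-1)\Lambda+O(\log\sigma).
\]
This proves that $\Lambda=O(\log\sigma)$.

By convexity, each of the slopes $\lambda_x'(0^+)$ is at most $\Lambda/a$. By Lemma
\ref{lem: convex}(2), their sum is at least $-k\deg\omega$. So each of them is
$O(\log\sigma)$. As $r\lambda_x'(0^+)\leq\lambda_x(r)\leq\Lambda$ on $[0,a]$, the
estimate for $\lambda_x$ follows on this interval.

In particular, Assumption \ref{ass} holds for every $x$ once $\sigma$ is large.
Applying the two propositions again, we obtain
\[
-O(\log\sigma)\leq\log|W(y)|\leq\log\|W\|_Y
\leq\lambda_x\bigl(\tfrac12\bigr)+\lambda_{x'}\bigl(\tfrac12\bigr)
-\sigma+O(\log\sigma).
\]
By Lemma \ref{lem: convex}(3), both $\lambda_x(\frac12)$ and $\lambda_{x'}(\frac12)$
are at most $\sigma/2+O(\log\sigma)$. We deduce \eqref{eq: flat}, and also that
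$\lambda_x(\frac12)=\sigma/2+O(\log\sigma)$.

Finally, the function $\mu=\lambda_x-\sigma g$ is convex on $(a,b)$ and bounded above
by $O(\log\sigma)$. The interval is symmetric about $\frac12$, so
$\mu(r)\geq2\mu(\frac12)-\mu(1-r)\geq-O(\log\sigma)$.
\end{proof}

\begin{corollary}\label{cor: radial zeros}
If $0\leq r<a$, then $X(r)$ contains $O_r(\log\sigma)$ zeros of $\phi$. If
$0<r_1\leq r_2<b$ and neither is equal to $a$, then the number of zeros in the annulus
$\{r_1\leq h\leq r_2\}$ in $B_x$ is
\[
\frac{p+1}{p-1}\,\sigma+O_{r_1,r_2}(\log\sigma)\quad\text{if }r_1<a<r_2,
\qquad\text{and}\qquad O_{r_1,r_2}(\log\sigma)\quad\text{otherwise}.
\]
\end{corollary}

\begin{proof}
The one-sided derivatives of a convex function lie between the slopes of the adjacent
chords. So Proposition \ref{prop: radial} gives
$\lambda_x'(r^\pm)=\sigma g'(r)+O_r(\log\sigma)$ for $r\neq0,a$. Now apply Lemma
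\ref{lem: convex}, noting that $1/(b-a)=(p+1)/(p-1)$.
\end{proof}

\subsection{Norms on discs}
The circles $h=a$ are the only ones on which Corollary \ref{cor: radial zeros} leaves
room for many zeros. To deal with them, we use that $W$ is nowhere very small.

\begin{lemma}\label{lem: W on discs}
Let $\Delta\subset Z_0$ be a closed disc of radius $\varepsilon>0$. Then
$\log\|W^2\|_\Delta\geq-O_\varepsilon(\log\sigma)$, uniformly in $\Delta$.
\end{lemma}

\begin{proof}
The discs $\Delta\subset Z_0\subset Z$ have a common centre, and the logarithm of the
supremum norm is a convex function of the logarithm of the radius. So this follows from
\eqref{eq: flat}.
\end{proof}

\begin{proposition}\label{prop: angular}
Let $E'\in X(\Cp)$ satisfy $h(E')=a$. For $\delta>0$, let $\Delta_\delta$ be the closed
disc of radius $p^{-a-\delta}$ around $E'$ in its residue disc. Then, uniformly in $E'$
and $\delta$,
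\[
\log\|F\|_{\Delta_\delta}=O\bigl((1+\delta)\log\sigma\bigr),
\]
and $\Delta_\delta$ contains $O\bigl((1+\delta^{-1})\log\sigma\bigr)$ zeros of $\phi$.
\end{proposition}

\begin{proof}
Let $E'\in B_{x'}$, and use the notation of \S\ref{sec: wronskian} for $x$. By
Proposition \ref{prop: katz}(3), the quotient of $E'$ by its canonical subgroup has
$h\geq b$. Using the dual isogeny, we see that $E'=\tau_0(w)$ for some
$w\in Y_0(\Cp)$.

Since $\partial$ is bounded on $Y_0$, there is a constant $C$ with
$\|\partial^nG/n!\|_{Y_0}\leq C^n\|G\|_{Y_0}$ for all $G\in\OO(Y_0)$ and $n\geq0$. For
small $\varepsilon$, Taylor expansion at $w$ therefore defines a section of
$Y_0\to Z_0$ through $w$, over a closed disc $\Delta$ of radius $\varepsilon$. Applying
the same bound to $G=t_{x'}\circ\tau_0$, we can choose $\varepsilon$, independently of
$w$ and $\phi$, so that $\tau_0$ maps this section into $\Delta_1$.

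On this section we have $|F_0|\ll\|F\|_{\Delta_1}$. By Proposition \ref{prop: radial}
we also have $|F_i|\leq\sigma^{O(1)}$ for all $i$. The operators $\nabla_i$ are bounded
on $\OO(\Delta)$, uniformly in $w$. Expanding the determinant gives
$\|W\|_\Delta\leq\sigma^{O(1)}\|F\|_{\Delta_1}$. By Lemma \ref{lem: W on discs}, it
follows that $\log\|F\|_{\Delta_1}\geq-O(\log\sigma)$.

The function $m(\delta)=\log\|F\|_{\Delta_\delta}$ is convex and non-increasing, and
$m(0^+)=\lambda_{x'}(a)=O(\log\sigma)$. We have just seen that $m(1)=O(\log\sigma)$.
Hence $m(0^+)-m(\delta)=O((1+\delta)\log\sigma)$ for all $\delta$, which is the first
claim. The number of zeros in $\Delta_\delta$ is at most $(m(0^+)-m(\delta))/\delta$,
which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: size}]
The first assertion follows from Proposition \ref{prop: radial} and Lemma
\ref{lem: convex}(1). So does the second when $\xi$ is on the skeleton. Otherwise $\xi$
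is the supremum norm on a closed disc, inside an open disc which is attached to the
skeleton at a point $\xi'$ with $h(\xi')=h(\xi)$. If $h(\xi)=a$, we apply Proposition
\ref{prop: angular}. If $h(\xi)\neq a$, then the open disc contains
$O_\xi(\log\sigma)$ zeros of $\phi$ by Corollary \ref{cor: radial zeros}. Hence
$\log|F(\xi)|=\log|F(\xi')|+O_\xi(\log\sigma)$.
\end{proof}

\subsection{The distribution of the zeros}

\begin{proof}[Proof of Theorem \ref{thm: zeros}]
A basis of neighbourhoods of $\xi_{x,a}$ is obtained by taking an annulus
$\{r_1\leq h\leq r_2\}$ in $B_x$, with $r_1<a<r_2$, and removing finitely many discs of
the kind considered in Proposition \ref{prop: angular}. By that proposition and
Corollary \ref{cor: radial zeros}, such a neighbourhood contains
$\frac{p+1}{p-1}\sigma+O(\log\sigma)$ zeros. By the same corollary, the total number of
zeros in $X(r)$ is $\#\Sing\cdot\frac{p+1}{p-1}\sigma+O(\log\sigma)$. Choosing a basic
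neighbourhood inside each of the given ones proves both counting statements. They imply
weak convergence, since every compact subset of $X^\circ$ lies in some $X(r)$.
\end{proof}

\begin{corollary}\label{cor: multiplicity}
For $r<b$, every zero of $\phi$ in $X(r)$ has multiplicity $O_r(\log\sigma)$.
\end{corollary}

\begin{proof}
Fix $r_0\in(\frac12,b)$, so that $r_0/p<a<1-r_0$. By Corollary
\ref{cor: radial zeros}, we need only consider a zero $E'$ with
$r_0/p\leq h(E')\leq1-r_0$. By Proposition \ref{prop: katz}(3), it has the form
$\tau_0(w)$ for some $x$ and some $w\in Y(\Cp)$ above the disc $\{v(t)\geq r_0\}$. If
$F$ vanishes to order $n$ at $E'$, then $W$ vanishes to order at least $n-p$ at $w$. By
\eqref{eq: flat}, the function $W^2$ has only $O(\log\sigma)$ zeros in that disc. As
$Y\to Z$ is \'etale, it follows that $n=O(\log\sigma)$.
\end{proof}

\begin{remark}\label{rem: sharp}
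Since $\#\Sing=(p-1)\deg\omega$, the number of zeros of $\phi$ in $X(r)$, for $a<r<b$,
is $(p+1)\sigma\deg\omega+O_r(\log\sigma)$. For a form of weight $0$ and tame level
$1$, this amounts to $(p+1)\sigma/12+O_r(\log\sigma)$ zeros on the $j$-line.

Take $p=2$. The $n$th cuspidal eigenform has slope $\sigma_n=1+2v((3n)!/n!)$ by
\cite{BC}. It has exactly $n$ zeros with $h\leq\frac12$, by the result of \cite{Loe}
recalled in the introduction. For $n=(4^m-1)/3$, Legendre's formula gives
$\sigma_n=4n-2m+1$, so $n-\sigma_n/4=(2m-1)/4\gg\log\sigma_n$. Thus the error term in
Theorem \ref{thm: zeros} is attained.
\end{remark}

\subsection{Integral weights}
Now let $\kappa=k\in\Z$, so that $s=0$ and $\phi=F$. By \cite[\S 5]{Buz}, $\phi$
extends to $\{\deg>0\}\subset X_0(p)$, where it satisfies
\begin{equation}\label{eq: eigen level p}
p\alpha\,\phi(E,C)=\sum_{D\neq C}\pi_D^*\,\phi(E/D,E[p]/D).
\end{equation}
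The preimage of $B_x$ in $X_0(p)$ is an open annulus, with a coordinate whose valuation
is $\deg$.

\begin{proof}[Proof of Theorem \ref{thm: integral}]
Let $\xi=(E,C)$ be a point of type $2$, and put $d=\deg C$. If $d>a$, the estimate for
$|\phi(\xi)|$ is Theorem \ref{thm: size}.

Suppose that $d=a$. Then $E\in Z_0$ for some $x$, and we lift $\xi$ to a point
$w\in Y_0$ with $D_0=C$. By \eqref{eq: eigen level p}, the function $G=F_1+\dots+F_p$
satisfies $|G(w)|=|p\alpha|\,|\phi(\xi)|$. We must show that
$\log|G(w)|=O_\xi(\log\sigma)$. The upper bound holds because
$\|F_i\|_{Y_0}\leq\sigma^{O(1)}$. For the lower bound, note that
$W=\Wr(F_0,G,F_2,\dots,F_p)$. The image of $w$ in $Z_0$ is the Gauss point of a disc,
so $\partial$ is bounded on its completed residue field. It is therefore also bounded
on the completed residue field of $w$, which is a finite extension. Hence
$|W(w)|\ll_\xi\sigma^{O(1)}|G(w)|$, and Lemma \ref{lem: W on discs} gives what we need.

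For $d<a$ we use induction on the least $j$ with $p^jd\geq a$. Here $C$ is not
canonical and $h(E)=pd<b$. In \eqref{eq: eigen level p}, the term with $D=H$ is
evaluated at a point of type $2$ and degree $pd$. By induction, the logarithm of its
norm is $\sigma\widetilde g(pd)+O_\xi(\log\sigma)$, and $\widetilde g(pd)>0$ because
$pd<b$. The other terms are evaluated in $X(a)$, so they are at most $\sigma^{O(1)}$.
For large $\sigma$ the term with $D=H$ therefore dominates, and
\[
\log|\phi(\xi)|=\sigma\bigl(1+\widetilde g(pd)\bigr)+O_\xi(\log\sigma)
=\sigma\widetilde g(d)+O_\xi(\log\sigma).
\]

It remains to count the zeros. The function $\widetilde g$ vanishes on $[b,1]$ and has
slope $-p^j(p+1)/(p-1)$ on $(p^{-j}a,p^{1-j}a)$ for $j\geq0$. Its slope thus jumps by
$(p+1)/(p-1)$ at $b$, and by $p^j(p+1)$ at $a/p^j$. As in Corollary
\ref{cor: radial zeros}, convexity shows that a fixed closed subannulus, whose ends
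avoid these break points, contains $\sigma$ times the total jump plus $O(\log\sigma)$
zeros. A fixed closed disc inside one of the annuli contains $O(\log\sigma)$ zeros, as
one sees by comparing the norms of $\phi$ on two slightly larger discs. Weak convergence
now follows as in the proof of Theorem \ref{thm: zeros}.
\end{proof}

\end{document}
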